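\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{microtype,parskip}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\G}{\overline{G}}
\newcommand{\obj}{\mathrm{Obj}}
\newcommand{\opt}{\mathrm{Opt}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Static Prices for Dynamic Matching with Abandonment:\\ The Optimal Competitive Ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}
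\maketitle

\begin{abstract}
Platforms that match people or perishable goods over time (ride-pooling, organ exchange, food donation) face a basic tension: waiting may bring a better match, but those who wait may leave without notice. The standard model has Poisson arrivals of finitely many types, exponential patience with type-dependent rates, and an arbitrary reward for each pair of types. No online policy can guarantee more than half the reward of a clairvoyant planner. Half was known to be attainable for a single good and under equal abandonment rates, and the general case was left open.

We prove that the optimal competitive ratio is exactly $1/2$, for arbitrary graphs and rates, and that \emph{one static price per type} attains it. The proof resembles the infinite-supply projection and pullback technique that Banerjee, Freund and Lykouris developed for shared vehicle systems. The ratio $1/2$ persists for all new-better-than-used patience distributions, for rewards that decay with waiting, and for buyers with gross substitutes valuations. For arbitrary patience distributions no constant ratio is possible, yet age-dependent prices earn half as much as a planner that foresees every arrival. In the standard model, a $(1/2-\eps)$-competitive policy can be computed in polynomial time.
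\end{abstract}

\section{Introduction}
\label{sec:intro}

Ride-pooling services, organ exchanges and food banks all run matching markets that never close. Participants arrive at random, stay for a while, and leave if they are not matched in time. The platform knows the statistics of this traffic, but it knows neither who will arrive next nor when anyone will leave.

Two features make these markets hard to control. The first is that every match has an \emph{externality}: it removes two agents who could have served later arrivals, and so changes the options of all other types. The second is that \emph{patience is heterogeneous}. A commuter may wait two minutes and a parcel two hours, so the queues of different types move on different timescales and become correlated in complicated ways.

Both features are present in the queueing model of Collina et al.~\cite{collina} and Aouad and Sarita\c{c}~\cite{aouad}. Agents of each type arrive as a Poisson process and abandon at a type-dependent rate, and each pair of types has a reward. The central question about this model is its \emph{competitive ratio}: what fraction of a clairvoyant planner's long-run reward can an online policy guarantee? The answer is at most $1/2$~\cite{kessel}. This value has been attained for a single type of good~\cite{kessel} and when abandonment rates are equal~\cite{arnosti}. For arbitrary rates, the best guarantee known to us is slightly above $1-1/\sqrt e\approx0.393$, and it requires a bipartite market in which one side never waits~\cite{patel,amani}. The known constants for general graphs are smaller still.

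We show that the answer is $1/2$ in general. Our proof has parallels with the framework of Banerjee, Freund and Lykouris~\cite{bfl} for pricing in shared vehicle systems. They elevate the objective by ignoring unavailability, evaluate it in a product-form system with infinite supply, and pull the result back by bounding the value of one additional unit. In their setting the finite system also has a product form. Ours does not, so we develop a pullback that needs no knowledge of the real system's stationary distribution.

\subsection{Outline of our Contributions}

In Section~\ref{sec:framework} we treat the standard model, with exponential patience. We give each type $i$ a price $p_i$. An arriving agent takes the waiting partner for whom the reward exceeds the sum of the two prices by the most, and waits if there is no such partner. For suitable prices this policy is $1/2$-competitive (Theorem~\ref{thm:main}), which is best possible. As a special case, this determines the competitive ratio of the multi-good stationary prophet inequality problem of~\cite{kessel}.

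In Section~\ref{sec:patience} we allow general patience distributions, and rewards that decrease with waiting time (Theorem~\ref{thm:general}). Static prices remain $1/2$-competitive whenever patience is new-better-than-used, a class that includes increasing hazard rates and fixed deadlines. Without a condition on patience the competitive ratio can be arbitrarily small. Even then, prices that rise with age earn half as much as the best planner that knows all arrivals in advance, and hence half as much as the best online policy.

Section~\ref{sec:applications} contains three further applications.
\begin{itemize}
\item In Section~\ref{ssec:bundles} buyers purchase bundles of perishable goods. Static posted prices achieve the optimal ratio $1/2$ for all gross substitutes valuations, including the matroid-constrained buyers of~\cite{patel}.
\item In Section~\ref{ssec:multi} we show that one randomized policy attains half of a clairvoyant planner's match rate on every pair of types simultaneously.
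\item In Section~\ref{ssec:compute} we compute a $(1/2-\eps)$-competitive policy in time polynomial in the input size and $1/\eps$.
\end{itemize}

\subsection{Technical Contributions}

Our analysis has three steps, which resemble those of~\cite{bfl}.
\begin{enumerate}
\item We bound the clairvoyant reward by an \emph{elevated objective}. It charges each agent's price once, and lets every arrival choose among all agents whose patience has not run out, whether or not they were already matched.
\item We evaluate this bound in an \emph{infinite-unit system}, where matching never uses an agent up. Its surplus splits exactly into one term per agent, namely the value of adding that agent to an \emph{empty} infinite-unit system.
\item We pull back to the real system. An additional agent is worth the most when the system is empty. So whenever a policy removes an agent, in whatever state, the loss is at most the term from the second step.
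\end{enumerate}
The new observation is that the same quantity appears in the last two steps. If we use it as the price, each match pays for its own externality, and the elevated objective is twice the resulting guarantee. Correlations between queues never have to be estimated.

\subsection{Related Work}

The trade-off between thickening and clearing a market with abandonment was studied by Akbarpour et al.~\cite{akbarpour}. For the weighted model, Collina et al.~\cite{collina} give a $1/8$-competitive policy. Aouad and Sarita\c{c}~\cite{aouad} compare against the best \emph{online} policy, obtaining $(1-1/e)/4$ in general and $1-1/e$ for bipartite markets with an impatient side. Li et al.~\cite{li} obtain constants below $1/2$ for non-exponential patience under additional conditions.

For bipartite markets with an impatient side, Kessel et al.~\cite{kessel} prove that $1/2$ is the optimal ratio for one good, and obtain $15/56$ for several goods. Patel and Wajc~\cite{patel} raise the latter to $1-1/\sqrt e$, and treat combinatorial buyers through contention resolution schemes, which cost a further constant factor. AmaniHamedani et al.~\cite{amani} improve both $1-1/\sqrt e$ and $1-1/e$ by small constants. We do not improve their guarantee against the online benchmark in this special case.

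The closest work is that of Arnosti and Simon~\cite{arnosti}. They prove that a greedy policy is $1/2$-competitive when all types have the same abandonment rate, or when the market is bipartite with one rate per side. Their key lemma bounds the probability that a set of types is available in terms of its mean queue length. That inequality can fail for unequal rates (Section~\ref{ssec:infinite}), and our pullback lemma contains a replacement for it.

Several ingredients come from prophet inequalities. The split of reward into revenue and surplus is standard~\cite{kw,fgl}. Prices defined by a fixed point appear in Gravin and Wang~\cite{gw} and Correa et al.~\cite{correa}. Ezra et al.~\cite{ezra} obtain $1/2$ for vertex arrivals in general graphs when the weights revealed by different arrivals are independent, an assumption that fails here. The difficulty caused by general random horizons was identified in~\cite{hks,alijani}. The formula in our second step is a path integral of marginal values, in the manner of Aumann and Shapley~\cite{aumann}. Finally, recent work on state-independent control includes tight guarantees for vehicle sharing~\cite{es} and stationary contention resolution for reusable resources~\cite{ann}.

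\section{Preliminaries}
\label{sec:model}

We first define the market and the class of pricing policies. We then introduce the infinite-unit system, and give an example of the difficulty caused by unequal abandonment rates.

\subsection{Basic Setting}

There are $n$ types. Agents of type $i$ arrive according to a Poisson process of rate $\lambda_i>0$, and the market is empty at time $0$. Agent $x$ has a type $i(x)$, an arrival time $t_x$ and a patience $T_x$, and is \emph{present} during $[t_x,t_x+T_x)$. For type $i$ we write $\G_i(a)=\PP[T_x>a]$ and $\tau_i=\EE[T_x]<\infty$. All arrival processes and patience times are independent. Each type is either \emph{patient}, with $\G_i(0)=1$, or \emph{impatient}, with $T_x=0$. Until Section~\ref{sec:patience}, patient types have $\G_i(a)=e^{-a/\tau_i}$.

Agents $x$ and $y$ are \emph{compatible} if $x$ arrived first and is present when $y$ arrives. Matching them earns $r_{i(x)i(y)}\ge0$. Rewards need not be symmetric, $r_{ii}$ may be positive, and a missing edge has reward zero. Each agent is matched at most once.

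An \emph{online policy} knows the parameters and observes arrivals and abandonments as they occur. It may match two present, unmatched agents at any time. It may also match an arriving agent, patient or not, to a present, unmatched one. Let $R(H)$ be its reward up to time $H$, and let $M(H)$ be the maximum reward of a matching of compatible agents that arrive by time $H$. We set
\[
\obj=\liminf_{H\to\infty}\frac{\EE[R(H)]}{H},\qquad
\opt=\limsup_{H\to\infty}\frac{\EE[M(H)]}{H},
\]
and call the policy \emph{$c$-competitive} if $\obj\ge c\cdot\opt$.

\subsection{Pricing Policies and Surplus}

Given prices $\p\in\R_+^n$, the \emph{surplus} of a pair of types is $s_{ij}=r_{ij}-p_i-p_j$. The \emph{static pricing policy} matches an arrival of type $j$ to a waiting agent whose type $i$ maximizes $s_{ij}$, provided that $s_{ij}>0$. Ties are broken by a fixed order on types. The policy makes no other matches.

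Let $\Q(t)$ count the present, unmatched agents of each type, and let $N_i(H)$ be the number of type-$i$ agents matched by time $H$. In state $\z$, surplus accrues at the expected rate
\[
f_\p(\z)=\sum_j\lambda_j\max_{i:\,z_i>0}s_{ij}^+,
\]
where $s^+=\max\{s,0\}$ and an empty maximum is zero. The reward of a match is its surplus plus two prices. Since arrivals are Poisson, the policy therefore earns
\begin{equation}
\label{eq:reward}
\EE[R(H)]=\sum_ip_i\,\EE[N_i(H)]+\EE\int_0^Hf_\p(\Q(t))\,dt .
\end{equation}
We write $\partial_if(\z)=f(\z+e_i)-f(\z)$, where $e_i$ is the $i$th unit vector.

\begin{defn}
\label{def:surplus}
A \emph{surplus function} is a function $f:\mathbb{N}_0^n\to\R_+$ with $f(\mathbf 0)=0$ such that every $\partial_if$ is nonnegative and non-increasing in each coordinate.
\end{defn}

The function $f_\p$ is a surplus function, because $\partial_if_\p(\z)=\sum_j\lambda_j\big(s_{ij}^+-\max_{k:z_k>0}s_{kj}^+\big)^+$.

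\subsection{The Infinite-Unit System and its Product Form}
\label{ssec:infinite}

Imagine that every agent carries infinitely many units, so that being matched does not remove it. The state $\Z(t)$ of this \emph{infinite-unit system} counts all present agents. It does not depend on the policy, and $\Q(t)\le\Z(t)$ always holds. Its coordinates are independent infinite-server queues, so they are independent Poisson variables with means
\[
\rho_i(t)=\lambda_i\int_0^t\G_i(a)\,da .
\]
We write $\rho_i=\lambda_i\tau_i$ for the limiting means, and $\Z(\infty)$ for a vector of independent Poisson variables with these means.

\paragraph{The difficulty with unequal rates.}
For a set $I$ of types, let $Q_I=\sum_{i\in I}Q_i$, and define $Z_I$ and $\rho_I$ likewise. With equal abandonment rates, the steady-state availability of $I$ satisfies~\cite{arnosti}
\begin{equation}
\label{eq:equal}
\PP[Q_I>0]\ \ge\ \frac{1-e^{-\rho_I}}{\rho_I}\,\EE[Q_I].
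\end{equation}
Now take $I=\{1,2\}$ with $\rho_1=\rho_2=1$, and let $\tau_2/\tau_1\to0$. Suppose that type $1$ is never removed, and that type $2$ is removed on arrival exactly when type $1$ is absent. The left side of~\eqref{eq:equal} tends to $1-1/e\approx0.63$. However, $\EE[Q_I]=2-1/e$, so the right side is about $0.71$. The fast type is available only when it is not needed.

\section{Our Approximation Framework}
\label{sec:framework}

In this section we prove the main result for exponential patience. We define the upper bound and the prices first, and then connect them through a chain of lemmas.

\subsection{Elevated Objective Function}

We elevate both terms of~\eqref{eq:reward}, by collecting the price of every agent and by computing surplus as if nobody had been used up. This gives the \emph{elevated objective}
\[
\widehat{\obj}(\p)=\sum_i\lambda_ip_i+\EE[f_\p(\Z(\infty))].
\]
It is a Lagrangian form of the linear programming bounds in~\cite{amani,arnosti}. The price $p_i$ is the multiplier of the conservation law that type $i$ cannot be matched faster than it arrives.

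\subsection{Pricing via the Value of an Additional Unit}

Suppose that we place one agent of type $i$ in an empty infinite-unit system. It is still present at time $t$ with probability $\G_i(t)$, and it then raises a surplus function $f$ by $\partial_if(\Z(t))$. We accordingly define the \emph{unit values} of $f$ as
\begin{equation}
\label{eq:unit}
w_i=\int_0^\infty\G_i(t)\,\EE[\partial_if(\Z(t))]\,dt .
\end{equation}
Impatient types have $w_i=0$. We denote the unit values of $f_\p$ by $\w(\p)$.

\begin{algorithm}[!h]
\caption{Unit-Value Pricing}
\label{alg:main}
\begin{algorithmic}[1]
\REQUIRE arrival rates $\lambda_i$, patience distributions $\G_i$, rewards $r_{ij}$.
\STATE Find $\p\in\R_+^n$ with $\p=\w(\p)$.
\STATE Output the static pricing policy with prices $\p$.
\end{algorithmic}
\end{algorithm}

\begin{prop}[existence of the prices]
\label{prop:fixed}
There exists $\p\in\R_+^n$ with $\p=\w(\p)$.
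\end{prop}
\begin{proof}
Let $B=\sum_j\lambda_j\max_ir_{ij}$. For $\p\ge0$, the marginal $\partial_if_\p(\z)$ lies in $[0,B]$ and is continuous in $\p$. By dominated convergence, $\w(\cdot)$ is a continuous map from $\prod_i[0,B\tau_i]$ to itself. Brouwer's theorem gives a fixed point.
\end{proof}

\subsection{The Approximation Guarantee}

Lemma~\ref{lem:upper} bounds the clairvoyant reward by the elevated objective, and Lemma~\ref{lem:split} expresses that bound through unit values. Lemmas~\ref{lem:unit} and~\ref{lem:pullback} form the pullback.

\begin{lemma}[from the clairvoyant planner to the elevated objective]
\label{lem:upper}
For all $\p\in\R_+^n$ and $H>0$, we have $\EE[M(H)]\le H\cdot\widehat{\obj}(\p)$.
\end{lemma}
\begin{proof}
Split the reward of each pair in an optimal matching into two prices and a surplus. Each agent's price is counted at most once. Charge the surplus to the later agent $y$, whose partner is present just before $t_y$. Then
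\[
M(H)\le\sum_{x:\,t_x\le H}p_{i(x)}+\sum_{y:\,t_y\le H}\ \max_{k:\,Z_k(t_y-)>0}s_{k\,i(y)}^+ .
\]
The two sums have expectations $H\sum_i\lambda_ip_i$ and $\int_0^H\EE[f_\p(\Z(t))]\,dt$. The integrand is at most $\EE[f_\p(\Z(\infty))]$, because $f_\p$ is monotone and $\rho_i(t)\le\rho_i$.
\end{proof}

\begin{lemma}[from the infinite-unit system to unit values]
\label{lem:split}
Every surplus function $f$ satisfies $\EE[f(\Z(\infty))]=\sum_i\lambda_iw_i$.
\end{lemma}
\begin{proof}
The marginals of $f$ are bounded by their values at $\mathbf 0$. For a vector of independent Poisson variables, termwise differentiation therefore shows that the derivative of $\EE[f]$ in the $i$th mean is $\EE[\partial_if]$. By the product form,
\[
\frac{d}{dt}\EE[f(\Z(t))]=\sum_i\lambda_i\G_i(t)\,\EE[\partial_if(\Z(t))].
\]
Now integrate over $t\ge0$ and use $f(\mathbf 0)=0$.
\end{proof}

In the next two proofs, states contain only patient types. The infinite-unit system is then a Markov chain with generator
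\[
\mathcal Lg(\z)=\sum_{i\text{ patient}}\Big(\lambda_i\,\partial_ig(\z)-\frac{z_i}{\tau_i}\,\partial_ig(\z-e_i)\Big).
\]

\begin{lemma}[an additional unit is worth most in the empty system]
\label{lem:unit}
For every surplus function $f$ there is a function $h$ with $h(\mathbf 0)=0$ such that, for all states $\z$ and patient types $i$,
\[
0\le\partial_ih(\z)\le w_i\qquad\text{and}\qquad\mathcal Lh(\z)=\sum_k\lambda_kw_k-f(\z).
\]
\end{lemma}
\begin{proof}
Let $\Z^\z(t)$ be the infinite-unit system started from $\z$, and put $g_t(\z)=\EE[f(\Z^\z(t))]$. One extra initial agent of type $i$ survives to time $t$ with probability $\G_i(t)$, independently of all others. We may also couple the systems so that $\Z^\z(t)\ge\Z(t)$. Hence
\begin{equation}
\label{eq:coupling}
0\le\partial_ig_t(\z)=\G_i(t)\,\EE[\partial_if(\Z^\z(t))]\le\G_i(t)\,\EE[\partial_if(\Z(t))].
\end{equation}
It follows that $h(\z)=\int_0^\infty(g_t(\z)-g_t(\mathbf 0))\,dt$ is finite and that $0\le\partial_ih\le w_i$.

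At each state, $\mathcal L$ is a finite combination of differences, so it commutes with the integral. The backward equation $\frac{d}{dt}g_t=\mathcal Lg_t$ then gives
\[
\mathcal Lh(\z)=\int_0^\infty\mathcal Lg_t(\z)\,dt=\lim_{t\to\infty}g_t(\z)-f(\z).
\]
By~\eqref{eq:coupling} the limit does not depend on $\z$, and by Lemma~\ref{lem:split} it equals $\sum_k\lambda_kw_k$.
\end{proof}

\begin{lemma}[from the infinite-unit system to the real system]
\label{lem:pullback}
For every surplus function $f$, every online policy and every $H>0$,
\[
\EE\int_0^Hf(\Q(t))\,dt+\sum_iw_i\,\EE[N_i(H)]\ \ge\ \sum_i\lambda_iw_i\,(H-\tau_i).
\]
\end{lemma}
\begin{proof}
Regard a patient agent that is matched on arrival as joining $\Q$ and being removed immediately. Then $\Q$ changes through arrivals and abandonments, which occur at the rates in $\mathcal L$, and through removals by the policy. Let $h$ be as in Lemma~\ref{lem:unit}. Each removal of a type-$i$ agent lowers $h(\Q)$ by at most $w_i$. The increments of $h$ are bounded, and the number of jumps by time $H$ has finite mean. Dynkin's formula therefore gives
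\[
\EE[h(\Q(H))]\ \ge\ H\sum_i\lambda_iw_i-\EE\int_0^Hf(\Q(t))\,dt-\sum_iw_i\,\EE[N_i(H)].
\]
The left side is at most $\sum_iw_i\,\EE[Z_i(H)]\le\sum_iw_i\lambda_i\tau_i$.
\end{proof}

\begin{theorem}[optimal competitive ratio for dynamic matching]
\label{thm:main}
For all arrival rates, abandonment rates and rewards, the policy of Algorithm~\ref{alg:main} satisfies
\[
\EE[R(H)]\ \ge\ \frac12\Big(1-\frac{\max_i\tau_i}{H}\Big)\,\EE[M(H)]\qquad\text{for all }H>\max_i\tau_i .
\]
In particular, it is $1/2$-competitive. No larger constant can be guaranteed by any online policy.
\end{theorem}
\begin{proof}
Let $V=\sum_i\lambda_ip_i$, and recall that $\p=\w(\p)$. Lemmas~\ref{lem:upper} and~\ref{lem:split} give $\EE[M(H)]\le2VH$. Equation~\eqref{eq:reward} and Lemma~\ref{lem:pullback} give $\EE[R(H)]\ge V(H-\max_i\tau_i)$. The last claim is due to~\cite{kessel}, and we include a proof in Appendix~\ref{app:tight}.
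\end{proof}

To compare the pullback with earlier work, apply Lemma~\ref{lem:pullback} to $f(\z)=\one\{z_I>0\}$ for a set $I$ of patient types. For $i\in I$, the number $\xi_i=\lambda_iw_i$ is the stationary probability that some agent from $I$ is present and the \emph{youngest} one has type $i$. In steady state, a fraction $\EE[Q_i]/\rho_i$ of type $i$ goes unmatched, so the lemma reads
\[
\PP[Q_I>0]\ \ge\ \sum_{i\in I}\xi_i\,\frac{\EE[Q_i]}{\rho_i}.
\]
This is tight in the limiting example of Section~\ref{ssec:infinite}. With equal rates the youngest agent is a uniformly random one, so $\xi_i=\EE[Z_i/Z_I]$ (with $0/0=0$), and we recover~\eqref{eq:equal}. The ratios $Z_i/Z_I$ are the weights by which~\cite{bfl} spread a state over its neighbors with one unit fewer. The next section works directly with the youngest-first version of these weights.

\section{Incorporating General Patience Times}
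\label{sec:patience}

We now allow arbitrary patience distributions with finite means. We also let the reward $r_{ij}(a)\ge0$ be a non-increasing function of the age $a$ of the earlier agent when the later one arrives. A distribution is \emph{new-better-than-used} (NBU) if $\G(a+s)\le\G(a)\G(s)$ for all $a,s\ge0$.

Without any condition on patience, no constant fraction of $\opt$ is attainable (Appendix~\ref{app:tight}). We therefore add a second benchmark. An \emph{arrival-aware planner} knows all arrival times and types in advance, but learns of each abandonment only when it occurs. We define $\opt^{\rm arr}$ like $\opt$, with $\EE[M(H)]$ replaced by the supremum of $\EE[R(H)]$ over such planners. Every online policy has $\obj\le\opt^{\rm arr}\le\opt$.

We use the following description of such a planner. Fix a patient agent $x$, say the $k$th arrival of type $i$. Keep all randomness other than $T_x$ fixed, and run the planner as if $x$ never abandoned. Let $A_x$ be the age at which it matches $x$, with $A_x=\infty$ if this does not happen at an age $a$ with $\G_i(a)>0$. The planner cannot tell this run from the real one until $x$ leaves. Consequently,
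\begin{equation}
\label{eq:age}
\text{$x$ is matched iff $T_x>A_x$, it then has age $A_x$, and $T_x$ is independent of $(t_x,A_x)$.}
\end{equation}
For a matched impatient agent we set $A_x=0$.

\subsection{Bounding the Value of a Unit with General Patience}

A \emph{pool} is a finite multiset of pairs $(i,a)$, each consisting of a type and an age with $\G_i(a)>0$. Let $\mathcal Z_{s,t}$ be the pool of agents that arrive in $(s,t]$ and are present at $t$, and let $\mathcal Z_t=\mathcal Z_{0,t}$. Let $\mathcal Q_t\subseteq\mathcal Z_t$ consist of the unmatched ones.

For a function $f$ on pools, write $f(i,a\mid S)=f(S+(i,a))-f(S)$. In this section, a \emph{surplus function} is a measurable $f$ with $f(\emptyset)=0$ whose marginals $f(i,a\mid S)$ are nonnegative, bounded, and non-increasing in both $S$ and $a$. Its unit values are
\[
w_i=\int_0^\infty\G_i(a)\,\phi_i(a)\,da,\qquad\text{where }\phi_i(a)=\EE[f(i,a\mid\mathcal Z_a)]
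\]
and $\phi_i(a)=0$ if $\G_i(a)=0$. This agrees with~\eqref{eq:unit} when $f$ ignores ages. We credit each agent with its marginal value relative to all \emph{younger} agents. That is, we set
\[
c_x(t)=f\big(i(x),\,t-t_x\mid\mathcal Z_{t_x,t}\big)\quad\text{if $x$ is present at $t$},\qquad c_x(t)=0\quad\text{otherwise}.
\]

\begin{lemma}[youngest-first weights]
\label{lem:weights}
Under every policy, $f(\mathcal Z_t)=\sum_xc_x(t)$ and $f(\mathcal Q_t)\ge\sum_{x\in\mathcal Q_t}c_x(t)$. Moreover, $\EE[f(\mathcal Z_t)]$ increases to $\sum_i\lambda_iw_i$ as $t\to\infty$.
\end{lemma}
\begin{proof}
Build $\mathcal Z_t$ by inserting agents from youngest to oldest. Agent $x$ is inserted into $\mathcal Z_{t_x,t}$, which gives the equality. If we build $\mathcal Q_t$ in the same way, then $x$ is inserted into a subset of $\mathcal Z_{t_x,t}$, which gives the inequality.

The arrivals after $t_x$ form a fresh copy of the arrival process, independent of $(t_x,T_x)$. Thus an agent of type $i$ that arrives at time $t-a$ has expected credit $\G_i(a)\phi_i(a)$ at time $t$. Summing over agents gives $\EE[f(\mathcal Z_t)]=\sum_i\lambda_i\int_0^t\G_i(a)\phi_i(a)\,da$.
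\end{proof}

A \emph{growth factor} for type $i$ is a non-decreasing function $\kappa_i$ with $\kappa_i(0)=1$ such that
\begin{equation}
\label{eq:growth}
\G_i(a+s)\le\kappa_i(a)\,\G_i(a)\,\G_i(s)\qquad\text{whenever $\G_i(a)>0$ and $s\ge0$}.
\end{equation}
We use two choices. The \emph{flat} factor $\kappa_i=1$ is valid for NBU patience. The \emph{rising} factor $\kappa_i=1/\G_i$ is valid for every patient type. Impatient types have $\kappa_i=1$ in both cases.

\begin{lemma}[from the infinite-unit system to the real system, with ages]
\label{lem:pullback2}
For every surplus function $f$, all growth factors and every online policy,
\[
\EE\int_0^Hf(\mathcal Q_t)\,dt+\EE\Big[\sum_{x\text{ matched by }H}\kappa_{i(x)}(A_x)\,w_{i(x)}\Big]\ \ge\ \int_0^H\EE[f(\mathcal Z_t)]\,dt .
\]
\end{lemma}
\begin{proof}
Impatient agents receive no credit and have unit value zero, so we ignore them. Let $\sigma_x=t_x+A_x$. An agent in $\mathcal Z_t\setminus\mathcal Q_t$ has $\sigma_x\le t$. By Lemma~\ref{lem:weights},
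\[
\int_0^H\big(f(\mathcal Z_t)-f(\mathcal Q_t)\big)\,dt\le\sum_xL_x,\qquad\text{where }L_x=\one\{\sigma_x\le H\}\int_0^\infty c_x(\sigma_x+s)\,ds .
\]
Fix an agent $x$ of type $i$, and work on the event $\sigma_x\le H$. Its marginal value can only grow if we reset its age to zero at time $\sigma_x$ and delete the competitors that have arrived by then. Thus
\[
c_x(\sigma_x+s)\le\one\{T_x>A_x+s\}\;f\big(i,s\mid\mathcal Z_{\sigma_x,\sigma_x+s}\big).
\]
Mark each arrival with its type and patience, and reveal the policy's random seed at time zero. Since the policy is online, $\sigma_x$ is a stopping time of this marked Poisson process. Hence $\mathcal Z_{\sigma_x,\sigma_x+s}$ is distributed as $\mathcal Z_s$ and is independent of $(t_x,A_x,T_x)$. We average over this pool, then over $T_x$ using~\eqref{eq:age}, and then apply~\eqref{eq:growth}:
\begin{align*}
\EE[L_x]&\le\EE\Big[\one\{\sigma_x\le H\}\int_0^\infty\G_i(A_x+s)\,\phi_i(s)\,ds\Big]\\
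&\le\EE\big[\one\{\sigma_x\le H\}\,\G_i(A_x)\,\kappa_i(A_x)\big]\,w_i
=\EE\big[\one\{\sigma_x\le H,\ T_x>A_x\}\,\kappa_i(A_x)\big]\,w_i .
\end{align*}
The last event says that $x$ is matched by time $H$. Summing over $x$ proves the lemma.
\end{proof}

\subsection{Pricing with General Patience}

Given $\p\in\R_+^n$, we now price an agent of type $i$ and age $a$ at $\kappa_i(a)p_i$. As before, each arrival takes a waiting partner of largest positive surplus. The surplus rate is
\[
f_\p(S)=\sum_j\lambda_j\max_{(i,a)\in S}\big(r_{ij}(a)-\kappa_i(a)p_i-p_j\big)^+ .
\]
This is a surplus function, because rewards do not rise and prices do not fall with age. Its marginals are continuous in $\p$ and at most $\sum_j\lambda_j\max_ir_{ij}(0)$. So the proof of Proposition~\ref{prop:fixed} again gives prices with $\p=\w(\p)$.

\begin{lemma}[from the benchmarks to the elevated objective]
\label{lem:upper2}
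For every $\p\in\R_+^n$, the quantity $\sum_i\lambda_ip_i+\sup_t\EE[f_\p(\mathcal Z_t)]$ is at least $\opt$ under flat factors, and at least $\opt^{\rm arr}$ under rising factors.
\end{lemma}
\begin{proof}
Split each reward into two prices and a surplus, all evaluated when the later agent arrives. As in Lemma~\ref{lem:upper}, the expected total surplus is at most $\int_0^H\EE[f_\p(\mathcal Z_t)]\,dt$. It remains to show that an agent $x$ of type $i$ pays at most $p_i$ in expectation, given $t_x$. This is immediate for flat factors and for impatient agents. Under rising factors, a matched patient agent pays at most $p_i/\G_i(A_x)$, since the match is made no earlier than the later arrival. By~\eqref{eq:age}, given $(t_x,A_x)$ it is matched with probability $\G_i(A_x)$.
\end{proof}

\begin{theorem}[approximation guarantee for general patience]
\label{thm:general}
Let rewards be non-increasing in waiting time, and let $\p=\w(\p)$.
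\begin{enumerate}
\item[(a)] If all patience distributions are NBU, then with flat factors the static prices $p_i$ achieve $\obj\ge\frac12\opt$.
\item[(b)] For arbitrary patience distributions with finite means, with rising factors the prices $p_i/\G_i(a)$ achieve $\obj\ge\frac12\opt^{\rm arr}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $V=\sum_i\lambda_ip_i$. By Lemma~\ref{lem:weights}, $\EE[f_\p(\mathcal Z_t)]$ increases to $V$, so Lemma~\ref{lem:upper2} bounds the relevant benchmark by $2V$. Since $\p=\w(\p)$, the left side of Lemma~\ref{lem:pullback2} is the policy's expected surplus plus its expected revenue, which equals $\EE[R(H)]$. Dividing by $H$ and letting $H\to\infty$ gives $\obj\ge V$.
\end{proof}

\section{Applications of our Framework}
\label{sec:applications}

The pullback holds for every surplus function, and Theorem~\ref{thm:main} holds for every reward matrix. We use this freedom to treat buyers of bundles, multiple objectives, and efficient computation.

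\subsection{Buyers with Combinatorial Valuations}
\label{ssec:bundles}

Suppose that the patient types are goods and the impatient types are buyers. A buyer of type $j$ may receive any set $S$ of present, unsold goods, which earns $v_j(S)$. The valuation $v_j$ is monotone, depends only on the multiset of types in $S$, and has $v_j(\emptyset)=0$. Here $\opt$ is the long-run welfare of a clairvoyant allocation.

We assume that $v_j$ has the \emph{gross substitutes} property on every finite set $E$ of goods. By a theorem of Ausubel and Milgrom~\cite{am}, this is equivalent to submodularity on $\R_+^E$ of the indirect utility
\[
u_j(\mathbf q)=\max_{S\subseteq E}\Big(v_j(S)-\sum_{x\in S}q_x\Big).
\]
Unit-demand valuations and weighted matroid rank functions are examples~\cite{paesleme}.

\begin{theorem}[approximation guarantee for gross substitutes]
If the lifetimes of goods are NBU and all valuations are gross substitutes, then some static posted prices, one per type of good, are $1/2$-competitive.
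\end{theorem}
\begin{proof}
At prices $\p$, each buyer purchases an available bundle of maximum utility. The surplus rate is
\[
f_\p(S)=\sum_j\lambda_j\max_{S'\subseteq S}\Big(v_j(S')-\sum_{x\in S'}p_{i(x)}\Big),
\]
which is monotone and ignores ages. To see that it is submodular, fix a finite set $E$ of goods and a number $C$ that exceeds all $v_j(E)$ and all $p_i$. For $S\subseteq E$, let $\mathbf q^S$ equal $p_{i(x)}$ on $S$ and $C$ elsewhere. Then $f_\p(S)=\sum_j\lambda_ju_j(\mathbf q^S)$. Submodularity follows from $\mathbf q^S\wedge\mathbf q^{S'}=\mathbf q^{S\cup S'}$ and $\mathbf q^S\vee\mathbf q^{S'}=\mathbf q^{S\cap S'}$.

The marginal of a good of type $i$ is thus at most $\sum_j\lambda_jv_j(\{i\})$, and it is continuous in $\p$. So $f_\p$ is a surplus function, and Brouwer's theorem gives prices with $\p=\w(\p)$. Let $V=\sum_i\lambda_ip_i$, summed over goods.

The value of any bundle is at most its price plus the buyer's best utility among all present goods. With Lemma~\ref{lem:weights}, this gives $\opt\le2V$. The policy's welfare is its surplus plus its revenue, so Lemma~\ref{lem:pullback2} gives $\obj\ge V$.
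\end{proof}

\subsection{Matching in Multi-Objective Settings}
\label{ssec:multi}

For the rest of this section we return to the setting of Section~\ref{sec:framework}. A platform may care about several objectives at once, such as total reward and the service rate of each type. Given any clairvoyant matching rule, let $m_{ij}(H)$ be the expected number of its pairs with earlier type $i$ and later type $j$ up to horizon $H$, divided by $H$. We call any limit point $\m^\star$ of $\m(H)$, as $H\to\infty$, a \emph{clairvoyant flow}.

A \emph{priority policy} gives each type an ordered list of acceptable partner types, and matches each arrival to the first available type on its list. Static pricing policies are priority policies. Every priority policy has long-run match rates, because it regenerates whenever $\Z$ returns to zero.

\begin{theorem}[approximation guarantee for all objectives at once]
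For every clairvoyant flow $\m^\star$, there is a distribution over priority policies whose expected match rates satisfy $m_{ij}\ge\frac12m^\star_{ij}$ for all $i,j$.
\end{theorem}
\begin{proof}
Let $\mathcal D$ be the set of matrices dominated by a convex combination of the rate matrices of the finitely many priority policies. This set is closed, convex and downward closed. If $\m^\star/2\notin\mathcal D$, then a separating hyperplane gives rewards $r_{ij}\ge0$ under which every priority policy earns less than $\frac12\sum_{i,j}r_{ij}m^\star_{ij}\le\frac12\opt$. This contradicts Theorem~\ref{thm:main}.
\end{proof}

\subsection{Computing the Prices}
\label{ssec:compute}

We replace Brouwer's theorem by a damped iteration. A direct iteration can be slow when an agent sees very many arrivals during its stay, so we first thin the market. Fix $\eps\in(0,1/2)$ and set
\[
\theta_{ij}=\min\Big\{1,\frac{1}{\eps\lambda_j\tau_i}\Big\},\qquad\text{with }\theta_{ij}=1\text{ if }\tau_i=0 .
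\]
In the \emph{thinned pricing policy}, an arrival of type $j$ inspects each waiting agent of type $i$ independently with probability $\theta_{ij}$. It then takes an inspected partner of largest positive surplus. With $I_j(u)=\{k:s_{kj}>u\}$, the surplus rate is
\[
\widetilde f_\p(\z)=\sum_j\lambda_j\int_0^\infty\Big(1-\prod_{k\in I_j(u)}(1-\theta_{kj})^{z_k}\Big)\,du .
\]
This is a surplus function, and~\eqref{eq:reward} holds with $\widetilde f_\p$ in place of $f_\p$. By the product form, its unit values are
\begin{equation}
\label{eq:thin}
\widetilde w_i(\p)=\sum_j\lambda_j\theta_{ij}\int_0^{s_{ij}^+}\!\!\int_0^\infty\G_i(t)\exp\Big(-\sum_{k\in I_j(u)}\theta_{kj}\rho_k(t)\Big)\,dt\,du .
\end{equation}
Throughout, we use the norm $\|\p\|=\sum_i\lambda_i|p_i|$ and the parameters $\eta=1/(2+n/\eps)$ and $\gamma=\eta\eps$.

\begin{algorithm}[!h]
\caption{Unit-Value Pricing by Damped Iteration}
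\label{alg:fast}
\begin{algorithmic}[1]
\REQUIRE rational $\lambda_i$, $\tau_i$, $r_{ij}$, and accuracy $\eps$.
\STATE Set $\p=\mathbf 0$.
\STATE Repeat $\lceil\gamma^{-1}\ln(8/\gamma)\rceil$ times: replace $\p$ by $\Phi(\p)=(1-\eta-\gamma)\p+\eta\widetilde\w(\p)$, evaluating each $\widetilde w_i(\p)$ to relative error $\gamma^2/16$.
\STATE Output the thinned pricing policy with prices $\p$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}[thinning nearly preserves the upper bound]
\label{lem:thin}
For all $\p\in\R_+^n$, we have $(1-\eps)\opt\le\|\p\|+\|\widetilde\w(\p)\|$.
\end{lemma}
\begin{proof}
Let $m_{ij}=m_{ij}(H)$ be the rates of an optimal matching. Separating prices from surplus gives
\[
\frac{\EE[M(H)]}{H}\le\|\p\|+\sum_j\int_0^\infty\sum_{i\in I_j(u)}m_{ij}\,du .
\]
Fix $j$ and $u$. Split $I_j(u)$ into the set $I$ of types with $\theta_{ij}=1$ and the set $I'$ of the others. Put $b=e^{-\rho_I}$ and $y=\sum_{i\in I'}\lambda_i/\lambda_j$. An arrival finds an agent from $I$ present with probability at most $1-b$. We also have $m_{ij}\le\lambda_i$ and $\sum_im_{ij}\le\lambda_j$. Therefore
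\[
\sum_{i\in I_j(u)}m_{ij}\le\lambda_j\min\{1,\,1-b+y\}.
\]
The corresponding integrand of $\|\widetilde\w(\p)\|=\EE[\widetilde f_\p(\Z(\infty))]$ is $\lambda_j(1-be^{-y/\eps})$. It thus suffices to show that
\[
1-be^{-y/\eps}\ge(1-\eps)\min\{1,\,1-b+y\}.
\]
This holds at $y=0$. It holds for $y\ge b$ because $be^{-b/\eps}\le\eps$. On $[0,b]$ the left side is concave and the right side is linear, so it holds there too.
\end{proof}

\begin{lemma}[the iteration contracts]
\label{lem:contract}
The map $\Phi$ sends $\R_+^n$ to itself, and $\|\Phi(\p)-\Phi(\p')\|\le(1-\gamma)\|\p-\p'\|$.
\end{lemma}
\begin{proof}
The first claim follows from $\eta+\gamma\le1$. For the second, it suffices to raise a single price $p_k$ by $\delta>0$. This lowers row $k$ and column $k$ of the matrix $(s_{ij})$ by $\delta$, and we make the two changes one after the other. Lemma~\ref{lem:split} gives $\|\widetilde\w\|=\EE[\widetilde f(\Z(\infty))]$ for every matrix $(s_{ij})$.

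First lower row $k$. In~\eqref{eq:thin} for $i=k$, each range of $u$ shrinks by at most $\delta$, and the integrand is unchanged on what remains. So $\widetilde w_k$ falls by some $\beta$ with
\[
0\le\beta\le\delta\sum_j\lambda_j\theta_{kj}\tau_k\le\delta n/\eps .
\]
For $i\ne k$, the sets $I_j(u)$ shrink, so $\widetilde w_i$ does not fall. Since $\widetilde f$ does not increase, these other coordinates change by at most $\lambda_k\beta$ in total norm.

Next lower column $k$. After shifting $u$, this deletes the range $u\in[0,\delta]$ from the term $j=k$ of~\eqref{eq:thin}. Hence no $\widetilde w_i$ rises. Since $\widetilde f$ falls by at most $\lambda_k\delta$, the change in $\widetilde\w$ has norm at most $\lambda_k\delta$.

The choice of $\eta$ ensures that $(1-\eta-\gamma)\delta-\eta\beta\ge0$. The change in $\Phi$ therefore has norm at most
\[
\lambda_k\big((1-\eta-\gamma)\delta-\eta\beta\big)+\eta\lambda_k\beta+\eta\lambda_k\delta=(1-\gamma)\lambda_k\delta.\qedhere
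\]
\end{proof}

\begin{theorem}[approximation guarantee in polynomial time]
Algorithm~\ref{alg:fast} runs in time polynomial in the input size and $1/\eps$, and its policy is $\frac12(1-3\eps)$-competitive.
\end{theorem}
\begin{proof}
The number of iterations is polynomial, and Appendix~\ref{app:integrals} shows how to carry out each one. Let $\p^\star$ be the fixed point of the contraction $\Phi$. If $\p^\star=\mathbf 0$, then $\opt=0$ by Lemma~\ref{lem:thin}, so assume otherwise.

Let $d=\|\p-\p^\star\|/\|\p^\star\|$, which is initially $1$. While $d\le1$, we have $\eta\|\widetilde\w(\p)\|\le\|\Phi(\p)\|\le2\|\p^\star\|$. An inexact step therefore turns $d$ into at most $(1-\gamma)d+\gamma^2/8\le1$. At termination $d\le\gamma/4$, so $\|\p^\star\|\le2\|\p\|$ and
\[
\eta\,\|\widetilde\w(\p)-(1+\eps)\p\|=\|\Phi(\p)-\p\|\le2\|\p-\p^\star\|\le\gamma\|\p\| .
\]
Writing $\widetilde\w=\widetilde\w(\p)$, we conclude that $\|\widetilde\w-\p\|\le2\eps\|\p\|$.

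Now combine~\eqref{eq:reward} with Lemma~\ref{lem:pullback} and the bounds $0\le\EE[N_i(H)]\le\lambda_iH$. This gives
\[
\obj\ge\sum_i\lambda_i\min\{p_i,\widetilde w_i\}
=\frac{\|\p\|+\|\widetilde\w\|-\|\widetilde\w-\p\|}{2}
\ge\frac{1-2\eps}{2}\big(\|\p\|+\|\widetilde\w\|\big),
\]
and Lemma~\ref{lem:thin} completes the proof.
\end{proof}

\section{Conclusions}

We have determined the competitive ratio of dynamic matching with abandonment. Neither unequal patience nor a non-bipartite graph makes the worst case harder than it is for a single perishable good. The policy that attains the ratio follows a simple rule: price each agent at the surplus it would add to an empty market in which nobody is used up.

On the technical side, our argument resembles the projection and pullback method of~\cite{bfl}, although here only the infinite-unit system has a product form. What we needed instead is that the value of an additional unit is largest in the empty state.

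Our proof uses two assumptions in an essential way. The first is that waiting agents are substitutes, which fails when matches involve three or more agents. The second is that arrival rates are constant, which lets us compare a matched agent with a new one. We do not know the optimal ratio without either assumption. It also remains open how closely an efficient policy can approach the best online policy.

\appendix

\section{Limits on the Competitive Ratio}
\label{app:tight}

Part (a) below is a result of~\cite{kessel}, and part (b) adapts the random-horizon examples of~\cite{hks,alijani}. We prove both for completeness.

\begin{prop}
(a) With exponential patience, no competitive ratio above $1/2$ can be guaranteed. (b) With arbitrary patience, no positive competitive ratio can be guaranteed.
\end{prop}
\begin{proof}
Both examples have one type of good, arriving at rate $\lambda$, and impatient buyers. A clairvoyant planner can give each good to the best buyer that arrives before the good leaves and before the next good arrives. Letting $\lambda\to0$, we get $\liminf\opt/\lambda\ge W$, where $W$ is the expected highest value among the buyers that arrive during one lifetime.

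(a) Let lifetimes be exponential with mean $1$, and let $\delta\in(0,1)$. Low buyers have value $1$ and rate $1/\delta$. High buyers have value $1/\delta$ and rate $\delta$. Then
\[
W\ge\frac1{1+\delta}+\Big(\frac1\delta-1\Big)\frac{\delta}{1+\delta}=\frac{2-\delta}{1+\delta}.
\]
An online policy earns at most $\EE\int_0^HQ(t)\,dt$ from high buyers, and this is the expected number of goods that abandon. From low buyers it earns at most the number of goods sold. Hence $\obj\le\lambda$, and the claim follows as $\delta\to0$.

(b) Fix an integer $L\ge1$ and put $K=2^{L+1}$. Let the lifetime $T$ take the values $K^{2\ell}$ for $\ell=0,\dots,L$, with $\PP[T\ge K^{2\ell}]=2^{-\ell}$. For $\ell=1,\dots,L$, buyers of type $\ell$ have value $2^\ell$ and rate $K^{1-2\ell}$. We have $T=K^{2\ell}$ with probability at least $2^{-\ell-1}$, and in that case a buyer of type $\ell$ appears with probability $1-e^{-K}$. So $W\ge L/4$.

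Now apply Lemma~\ref{lem:upper2} with rising factors, price $1$ for the good and price $0$ for buyers. A buyer of type $\ell$ has positive surplus only with goods younger than $K^{2\ell-2}$, and such a good is present with probability at most $\lambda K^{2\ell-2}$. Therefore
\[
\opt^{\rm arr}\le\lambda+\sum_{\ell=1}^LK^{1-2\ell}\cdot2^\ell\cdot\lambda K^{2\ell-2}\le2\lambda .
\]
As $\lambda\to0$, the ratio of every online policy is at most $8/L+o(1)$.
\end{proof}

\section{Evaluating the Unit Values}
\label{app:integrals}

We show that~\eqref{eq:thin} can be computed to relative error $O(\zeta)$ in time polynomial in the input size and $1/\zeta$. For each $j$, the set $I_j(u)$ changes at most $n$ times as $u$ varies. So $\widetilde w_i(\p)$ is a combination, with nonnegative rational coefficients, of at most $n^2$ integrals $\int_0^\infty\psi(t)\,dt$.

For a patient type $i$, each integrand $\psi$ is decreasing and satisfies
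\[
e^{-t/J}\le\psi(t)\le e^{-t/\tau_i},\qquad\text{where }\frac1J=\frac1{\tau_i}+\sum_k\lambda_k .
\]
The integral is therefore at least $J$. The ranges $t<\zeta J$ and $t>t_{\max}=\tau_i\ln(\tau_i/(\zeta J))$ each contribute at most $\zeta J$. Between them we use a geometric grid of ratio $1+\zeta$, which has polynomially many points. Since $\psi$ is decreasing, the upper Riemann sum is at most $1+\zeta$ times the lower sum, plus $\zeta^2J$ for the first cell. Finally, it suffices to evaluate $\psi$ to absolute error $\zeta J/t_{\max}$, which takes polynomially many bits.

\end{document}
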